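\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\def\e{\varepsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\de{\delta}
\def\La{\Lambda}
\def\si{\sigma}
\def\Om{\Omega}
\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\sM{{\mathsf M}}
\def\ee{{\rm e}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{MainProp}[MainThm]{Proposition}

\swapnumbers
\newtheorem{Thm}{Theorem}[section]
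\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Corollary}[Thm]{Corollary}
\newtheorem{Proposition}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}

\title[Generic lattice ground states.]
{Generic lattice ground states have zero entropy and need not be periodic.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\parskip +5pt

\begin{abstract}
We show that in every dimension the ground state of a typical short range
interaction on $\Z^d$ has zero entropy, and that for $d\ge 2$ there is an open
set of interactions with no periodic ground state.
\end{abstract}

\maketitle

\tableofcontents

Let $\cA$ be a set of $q\ge 2$ symbols and let $d\ge 1$. The group $\Z^d$ acts
on $\cA^{\Z^d}$ by $(\si^px)_z=x_{z+p}$. A configuration is {\it periodic} if
its orbit is finite. Write
$$
B_n:=\{-n,\ldots,n\}^d,\qquad Q_n:=\{0,\ldots,n-1\}^d.
$$
A {\it subshift of finite type} is a non-empty set of the form
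\begin{equation}\label{sft}
\Om=\{\,x\in\cA^{\Z^d}\;|\;\forall p\in\Z^d\quad (\si^px)|_{B_{r_0}}\in\cF\,\},
\qquad \cF\subset\cA^{B_{r_0}}.
\end{equation}
Let $\cM(\Om)$ be the set of invariant Borel probabilities on $\Om$, and let
$h(\mu)$ be the entropy per site of $\mu\in\cM(\Om)$.

We regard a continuous function $f:\Om\to\re$ as the energy of the site $0$.
Its {\it ground energy} and its set of {\it ground states} are
$$
e(f):=\min_{\mu\in\cM(\Om)}\int f\,d\mu,
\qquad
\cM_{\min}(f):=\Big\{\,\mu\in\cM(\Om)\;\Big|\;\int f\,d\mu=e(f)\,\Big\}.
$$
The decay of the interaction is measured by
$$
\var_nf:=\sup\{\,|f(x)-f(y)|\;:\;x|_{B_n}=y|_{B_n}\,\}.
$$
A {\it weight} is a non-decreasing sequence $w=(w_n)_{n\ge0}$ with $w_n\ge 1$ and
$$
a(w):=\liminf_n\frac{\log w_n}{\log n}>0.
$$
Let $C_w(\Om)$ be the Banach space of functions with
$$
\|f\|_w:=\|f\|_\infty+\sup_n\, w_n\var_nf<\infty .
$$
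The weights $w_n=\ee^{\lambda n}$ give the H\"older and Lipschitz spaces and
have $a(w)=\infty$. The weights $w_n=(n+1)^a$ give interactions with power
decay. A Borel set $\cE\subset C_w(\Om)$ is {\it prevalent} (Hunt, Sauer and
Yorke~\cite{HSY}) if some compactly supported probability on $C_w(\Om)$ gives
measure $1$ to every translate of $\cE$.

Call $w$ {\it summable} if $\sum_n n^{d-1}/w_n<\infty$. If $w$ is summable and
$f\in C_w(\cA^{\Z^d})$, we say that $x$ is a {\it ground configuration} if
\begin{equation}\label{gc}
\sum_{p\in\Z^d}\big[f(\si^py)-f(\si^px)\big]\ge 0
\end{equation}
for every $y$ which differs from $x$ at finitely many sites. The ground
configurations form a compact invariant set $\cN(f)$. It is the lattice
counterpart of the Ma\~n\'e set of a Lagrangian.

There are two classical questions about a typical interaction. One is whether it
obeys the third law of thermodynamics, that is, whether its ground states have
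zero entropy (cf. Aizenman and Lieb~\cite{AL}). The other is the crystal
problem: whether it has a periodic ground state (cf. Radin~\cite{Ra2}). Our
first result answers the first question.

\begin{MainThm}\label{TA}
If $\Om\subset\cA^{\Z^d}$ is a subshift of finite type and $w$ is a weight, then
$$
\cE_0:=\{\,f\in C_w(\Om)\;|\;\cM_{\min}(f)\text{ is a single measure, of zero entropy}\,\}
$$
is a dense $G_\de$ subset of $C_w(\Om)$. If $a(w)=\infty$, then $\cE_0$ is also
prevalent.
\end{MainThm}

\begin{MainCor}\label{CB}
For $f\in\cE_0$ the entropy of the equilibrium states of $-\beta f$ tends to $0$
as $\beta\to+\infty$. If moreover $\Om=\cA^{\Z^d}$ and $w$ is summable, then
$\cN(f)$ has zero topological entropy.
\end{MainCor}

For $d\ge 2$ the answer to the second question is negative, already with two
symbols.

\begin{MainThm}\label{TC}
Let $d\ge 2$. There are a subshift of finite type $X\subset\cA^{\Z^d}$, with no
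periodic configuration and with a unique invariant probability $\mu_X$, a
function $f_0:\cA^{\Z^d}\to\{0,1\}$ of finitely many coordinates, and $\e_0>0$
such that for all $g:\cA^{\Z^d}\to\re$,
$$
\|g\|_\infty+\sum_{n\ge1}n^{d-1}\var_ng<\e_0
\qquad\Longrightarrow\qquad
\cM_{\min}(f_0+g)=\{\mu_X\}.
$$
In particular, for every summable weight there is a non-empty open set in
$C_w(\cA^{\Z^d})$ whose elements have no periodic ground state and no periodic
ground configuration.
\end{MainThm}

The same construction shows that Theorem~\ref{TA} becomes false when the range
of the interactions is fixed.

\begin{MainProp}\label{PD}
Let $d=2$ and let $r$ be large. In the finite dimensional space of functions on
$\cA^{\Z^2}$ which depend only on $x|_{Q_r}$, there is a non-empty open set
whose elements have a ground state of positive entropy.
\end{MainProp}

For $d=1$ and H\"older functions both questions have a positive answer.
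Morris~\cite{Mo1} proved generic zero entropy and Contreras~\cite{Co1} proved
generic periodicity. See Hao, Koval and Li~\cite{HKL} for prevalence, and
Huang, Jenkinson, Xu and Zhang~\cite{HJXZ} for other one dimensional shift
spaces. Zhao~\cite{Zh} studies generic zero entropy for nonlacunary semigroups
of circle maps, where measure rigidity is available. As far as we know, both
questions were open for H\"older functions on $\cA^{\Z^d}$ with $d\ge 2$.

Aperiodic tilings give isolated finite range models without periodic ground
states (Radin~\cite{Ra1}), but such models can be unstable: see Mi\k{e}kisz and
Radin~\cite{MR} and, for the Robinson tiling, Gonschorowski, Quas and
Siefken~\cite{GQS}. The closest result to Theorem~\ref{TC} is due to
Mi\k{e}kisz~\cite{Mi1}, \cite{Mi2}. He builds an aperiodic ground state which
survives small changes of the two-body potentials, and he relates stability to a
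{\it strict boundary condition} on the number of occurrences of patterns. We do
not know of an earlier finite range example which is stable under perturbations
of every finite range.

For Theorem~\ref{TA} we take the scheme which Contreras~\cite{Co2} applies to
hyperbolic Ma\~n\'e sets, and which goes back to~\cite{Mo1}. One approximates a
minimizing measure extremely well by an object of low complexity, adds a channel
along this object, and concludes with the semicontinuity of the entropy. In
those papers the object is the short periodic orbit of Bressaud and
Quas~\cite{BQ}, which exists because consecutive long words are almost
independent. Periodic orbits cannot do this job when $d\ge 2$: if $f_0$ counts
the violations of an aperiodic tiling rule, an orbit with $P$ points has energy
at least $1/P$. The almost independence of blocks does survive. In
section~\ref{sapp} we combine it with a coding device of Li and El
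Gamal~\cite{LE} to obtain measures which use few patterns of size $m$, and whose
excess energy comes only from interactions of range $\ee^{\eta m^d}$ or more.
The channel is added in section~\ref{sch}.

For Theorem~\ref{TC} we need a tiling on which no channel can act, because any
two large blocks of the same level contain each small pattern exactly the same
number of times. In section~\ref{sbal} we obtain one from the self-simulating
tilings of Durand, Romashchenko and Shen~\cite{DRS}, by balancing the
computation inside each block. The balancing is modelled on dual rail circuits
(cf. Tiri and Verbauwhede~\cite{TV}). Stability is deduced in
section~\ref{sstab}. Appendices~\ref{AE} and~\ref{AC} contain what we need about
entropy and about circuits.

\section{Ground states and ground configurations.}

\begin{Lemma}\label{Lusc}
Suppose that $f_n\to f$ uniformly, $\mu_n\to\mu$ in $\cM(\Om)$ and
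$\int f_n\,d\mu_n-e(f_n)\to 0$. Then $\mu\in\cM_{\min}(f)$ and
$h(\mu)\ge\limsup_n h(\mu_n)$.
\end{Lemma}

\begin{proof}
We have $|e(f_n)-e(f)|\le\|f_n-f\|_\infty$ and
$\int f_n\,d\mu_n\to\int f\,d\mu$. By~\eqref{hinf} the entropy is an infimum of
continuous functions of the measure, so it is upper semicontinuous.
\end{proof}

The next lemma is well known.

\begin{Lemma}\label{Lgc}
If $w$ is summable and $f\in C_w(\cA^{\Z^d})$, then every invariant probability
supported in $\cN(f)$ is a ground state.
\end{Lemma}

\begin{proof}
Let $x\in\cN(f)$ and $x'\in\cA^{\Z^d}$. Let $y$ be equal to $x'$ on $Q_n$ and to
$x$ elsewhere. If $p\in Q_n$ is at distance $k$ from $\Z^d\setminus Q_n$ in the
sup norm, then $|f(\si^py)-f(\si^px')|\le\var_{k-1}f$. If $p\notin Q_n$ is at
distance $k$ from $Q_n$, then $|f(\si^py)-f(\si^px)|\le\var_{k-1}f$. There are
$O(n^{d-1}k^{d-1})$ sites of either kind. So~\eqref{gc} gives
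$$
\sum_{p\in Q_n}f(\si^px)\le\sum_{p\in Q_n}f(\si^px')+O(n^{d-1}),
$$
uniformly in $x$ and $x'$. Integrate $x$ with the given measure and $x'$ with a
ground state, divide by $n^d$ and let $n\to\infty$.
\end{proof}

\noindent{\bf Proof of Corollary~\ref{CB}:}

An equilibrium state $\mu_\beta$ maximizes $h(\mu)-\beta\int f\,d\mu$. Hence
$\int f\,d\mu_\beta\le e(f)+\beta^{-1}\log q$, and the first statement follows
from Lemma~\ref{Lusc}. The second follows from Lemma~\ref{Lgc} and the
variational principle.
\qed

\section{Approximation by measures with few patterns.}\label{sapp}

For a finite set $F\subset\Z^d$ let $H_\mu(F)$ be the entropy of the pattern
$x|_F$ under $\mu$. Given $\eta>0$, write
\begin{equation}\label{km}
k_m:=\big\lceil \ee^{\eta m^d}\big\rceil.
\end{equation}
The following proposition takes the place of the periodic approximation of
Bressaud and Quas. We refill large cubes as a function of their boundary, an
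operation used by Quas and Trow~\cite{QT} to lower the entropy. By itself this
only lowers the entropy of patterns larger than the cubes. Here the refilling is
chosen so that the entropy is already small for patterns of size $m$, which are
exponentially smaller than the cubes.

\begin{Proposition}\label{Papp}
Let $f:\Om\to\re$ be continuous and let $\eta>0$. For large $m$ there are
$\nu_m\in\cM(\Om)$ such that
\begin{equation}\label{eapp}
\int f\,d\nu_m\le e(f)+3\var_{k_m}f
\qquad\text{and}\qquad
\limsup_m\frac{H_{\nu_m}(Q_m)}{m^d}\le d\,\eta.
\end{equation}
\end{Proposition}

\begin{proof}
Fix $\mu\in\cM_{\min}(f)$. Let $m$ be so large that $k:=k_m\ge r_0$, with $r_0$
from~\eqref{sft}. Put
$$
n:=(m+2)k,\qquad I:=\{2k,\ldots,n-1\}^d,\qquad F:=Q_{n+2k}\setminus I.
$$
We call the cubes $I+nz$, $z\in\Z^d$, {\it rooms}, and $F+nz$ the {\it frame} of
$I+nz$. No frame meets a room. A translate of $B_k$ has diameter $2k$, so
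\begin{equation}\label{window}
\text{each $p+B_k$ either misses all rooms or lies in some $(I\cup F)+nz$.}
\end{equation}
The side of $I$ is $mk$. Divide $I$ into $J:=k^d$ translates $C_1,\ldots,C_J$ of
$Q_m$.

\medskip
{\it Step 1.} {\sl A random rule to fill a room.}

Let $x$ have law $\mu$, and let $U:=x|_F$ and $V_j:=x|_{C_j}$. For each $j$
apply Lemma~\ref{Lcode} to the pair $\big((U,V_1,\ldots,V_{j-1}),V_j\big)$. This
gives random maps $\Ga_1,\ldots,\Ga_J$, which we take independent of each other
and of $x$. Write $\Ga=(\Ga_1,\ldots,\Ga_J)$. For a pattern $u$ on $F$ of
positive measure define inductively
$$
v_j(u):=\Ga_j\big(u,v_1(u),\ldots,v_{j-1}(u)\big).
$$
The map $\Ga_j$ is independent of $(U,v_1(U),\ldots,v_{j-1}(U))$. By induction
on $j$,
\begin{equation}\label{law}
\big(U,v_1(U),\ldots,v_J(U)\big)\text{ has the same law as }x|_{I\cup F}.
\end{equation}

Let $H_j(\Ga)$ be the entropy of $v_j(U)$ when $\Ga$ is held fixed, and let
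$\bar H(\Ga):=\frac 1J\sum_jH_j(\Ga)$. Conditioning does not increase entropy,
so Lemma~\ref{Lcode} gives, for every $\de>0$,
\begin{align*}
\E\,H_j(\Ga)&\le H(v_j(U)\,|\,\Ga_j)\\
&\le H_\mu(Q_m)-H(V_j\,|\,U,V_1,\ldots,V_{j-1})+\de\, m^d\log q+C_\de.
\end{align*}
By the chain rule and~\eqref{hinf},
$$
\sum_{j=1}^JH(V_j\,|\,U,V_1,\ldots,V_{j-1})
\ge H_\mu(I)-H_\mu(F)\ge J\,m^d\,h(\mu)-\#F\,\log q.
$$
Since $\#F=J\,[(m+4)^d-m^d]$, we get
$$
\E\,\bar H(\Ga)\le\big[H_\mu(Q_m)-m^dh(\mu)\big]
+\big[(m+4)^d-m^d\big]\log q+\de\,m^d\log q+C_\de.
$$
The first bracket is $o(m^d)$ by~\eqref{hinf}. This is the almost independence
of blocks. As $\de$ is arbitrary,
\begin{equation}\label{Hbar}
\E\,\bar H(\Ga)=o(m^d).
\end{equation}

\medskip
{\it Step 2.} {\sl The measure and its energy.}

Fix a value of $\Ga$ of positive probability. For $\mu$-almost every $x$ define
$\Phi_\Ga(x)$ as follows. Keep $x$ outside the rooms. In each room write
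$v_1(u),\ldots,v_J(u)$, where $u$ is the pattern of $x$ on the frame of that
room. The same $\Ga$ is used in all the rooms, so $\Phi_\Ga$ commutes with the
shifts in $n\Z^d$. By~\eqref{law} the pattern of $\Phi_\Ga(x)$ on each
$(I\cup F)+nz$ has positive $\mu$-measure. Then~\eqref{window} and $k\ge r_0$
imply that $\Phi_\Ga(x)\in\Om$. Therefore
$$
\nu_\Ga:=\frac 1{n^d}\sum_{p\in Q_n}(\si^p\circ\Phi_\Ga)_*\mu\;\in\cM(\Om).
$$
By~\eqref{window} and~\eqref{law}, the average $\E\,\nu_\Ga$ has the same
marginal on $B_k$ as $\mu$. Hence
\begin{equation}\label{Eexc}
\E\Big[\int f\,d\nu_\Ga-e(f)\Big]\le\var_kf.
\end{equation}
The random variables in~\eqref{Hbar} and~\eqref{Eexc} are non-negative. By
Markov's inequality there is a value of $\Ga$ at which each of them is at most
three times its mean. Let $\nu_m:=\nu_\Ga$ for this value. It satisfies the
first inequality in~\eqref{eapp}, and $\bar H(\Ga)=o(m^d)$.

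\medskip
{\it Step 3.} {\sl The entropy.}

For $p\in Q_n$ let $H^p$ be the entropy of $\Phi_\Ga(x)|_{p+Q_m}$.
By~\eqref{mix},
$$
H_{\nu_m}(Q_m)\le d\log n+\frac 1{n^d}\sum_{p\in Q_n}H^p.
$$
If $p+Q_m\subset I$, then $H^p$ is at most the sum of $H_j(\Ga)$ over the cubes
$C_j$ which meet $p+Q_m$. Each $C_j$ is met for at most $(2m)^d$ values of $p$,
and $Jm^d\le n^d$. So these $p$ contribute at most $2^d\bar H(\Ga)=o(m^d)$ to
the average. The other $p$ have $H^p\le m^d\log q$, and their proportion is
$1-\big(\frac{mk-m+1}{(m+2)k}\big)^d=o(1)$. Finally
$d\log n=d\,\eta\,m^d+o(m^d)$.
\end{proof}

The next lemma compares the error in~\eqref{eapp} with the size of the
perturbations that we can afford on $Q_m$.

\begin{Lemma}\label{Lw}
If $0\le b<a(w)$, then
$\displaystyle\liminf_m\,\frac{k_m^b\,w_m}{w_{k_m}}=0$.
\end{Lemma}

\begin{proof}
Otherwise there are $C$ and $m_0$ such that $k_m>m$ and
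$w_{k_m}\le C\,k_m^b\,w_m$ for all $m\ge m_0$. Let $m_{j+1}:=k_{m_j}$. Then
$\log m_{j+1}/\log m_j\to\infty$, and
$$
\log w_{m_j}\le\log w_{m_0}+j\log C+b\sum_{i=1}^j\log m_i=(b+o(1))\log m_j.
$$
This gives $a(w)\le b$, a contradiction.
\end{proof}

\section{Small entropy inside a channel.}\label{sch}

\noindent{\bf Proof of Theorem~\ref{TA}:}

For $u\in\cA^{Q_m}$ let $[u]:=\{x\in\Om\,:\,x|_{Q_m}=u\}$. For $\ga>0$ define
\begin{align*}
\cE_\ga&:=\{\,f\in C_w(\Om)\;|\;\forall\mu\in\cM_{\min}(f)\quad h(\mu)<\ga\,\},\\
\cU_{u,\ga}&:=\{\,f\in C_w(\Om)\;|\;\forall\mu,\mu'\in\cM_{\min}(f)\quad
|\mu[u]-\mu'[u]|<\ga\,\}.
\end{align*}
The set $\cE_0$ is the intersection of these sets over all patterns $u$ and all
rational $\ga>0$. By Baire's theorem, the first statement follows once we show
that they are open and dense.

\medskip
{\it Step 1.} {\sl Openness.}

By Lemma~\ref{Lusc} and the compactness of $\cM(\Om)$, the complements of
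$\cE_\ga$ and $\cU_{u,\ga}$ are closed under uniform limits.

\medskip
{\it Step 2.} {\sl Density.}

Let $f\in C_w(\Om)$. The function $t\mapsto e(f+t\one_{[u]})$ is concave, and
$\mu[u]$ is a supergradient at $t$ for every
$\mu\in\cM_{\min}(f+t\one_{[u]})$. So $f+t\one_{[u]}\in\cU_{u,\ga}$ at every
point of differentiability. Hence $\cU_{u,\ga}$ is dense.

Now take $\eta>0$ and the measures $\nu_m$ given by Proposition~\ref{Papp} for
$f$. Define a probability vector $\rho_m$ on $\cA^{Q_m}$ and the {\it channel}
$\phi_m$ by
$$
\rho_m(u):=\tfrac 12\big(\nu_m[u]+q^{-m^d}\big),
\qquad
\phi_m(x):=-\frac 1{m^d}\log\rho_m\big(x|_{Q_m}\big).
$$
Then $0\le\phi_m\le\kappa:=\log(2q)$ and $\|\phi_m\|_w\le 2\kappa\,w_m$.
From~\eqref{hinf} and~\eqref{gibbs},
\begin{equation}\label{hphi}
\forall\mu\in\cM(\Om)\qquad h(\mu)\le m^{-d}H_\mu(Q_m)\le\int\phi_m\,d\mu.
\end{equation}
From $\rho_m(u)\ge\frac 12\nu_m[u]$ and~\eqref{eapp},
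\begin{equation}\label{phinu}
\limsup_m\int\phi_m\,d\nu_m\le d\,\eta.
\end{equation}

Given $\e>0$ let $t_m:=\e/(2\kappa w_m)$, so that $\|t_m\phi_m\|_w\le\e$. If
$\mu\in\cM_{\min}(f+t_m\phi_m)$, then
$$
e(f)+t_m\int\phi_m\,d\mu\le\int(f+t_m\phi_m)\,d\nu_m
\le e(f)+\frac{3\|f\|_w}{w_{k_m}}+t_m\int\phi_m\,d\nu_m.
$$
With~\eqref{hphi} this gives
$$
h(\mu)\le\int\phi_m\,d\nu_m+\frac{6\kappa\|f\|_w}{\e}\cdot\frac{w_m}{w_{k_m}}.
$$
Choose $\eta=\ga/(2d)$. By~\eqref{phinu} and Lemma~\ref{Lw} with $b=0$, the
right hand side is smaller than $\ga$ for some $m$. For this $m$ we have
$f+t_m\phi_m\in\cE_\ga$.

\medskip
{\it Step 3.} {\sl Prevalence.}

Suppose that $a(w)=\infty$. We perturb with independent coefficients, as in
Bochi and Zhang~\cite{BZ} and Morris~\cite{Mo2}. Let $a_m:=2^{-m}/w_m$ and
$$
g_t:=\sum_{m\ge 1}a_m\sum_{u\in\cA^{Q_m}}t_u\,\one_{[u]},
$$
where the $t_u$ are independent and uniform in $[0,1]$. The $m$-th term has norm
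at most $2^{1-m}$. So $t\mapsto g_t$ is continuous for the product topology, and
the law of $g_t$ has compact support. Fix $f\in C_w(\Om)$. We have to show that
$f+g_t\in\cE_0$ almost surely.

Write $P(t):=e(f+g_t)$ and $s_m:=2^{-m}q^{-m^d}$. For $u\in\cA^{Q_m}$ let
$t^{u\pm}$ be obtained from $t$ by replacing $t_u$ with $t_u\pm s_m$, and put
$$
D_u(t):=\frac{2P(t)-P(t^{u+})-P(t^{u-})}{s_m\,a_m},
\qquad
D_m(t):=\sum_{u\in\cA^{Q_m}}D_u(t).
$$
By concavity $D_u\ge 0$. Fix all the coordinates except $t_u$. The function
$\Delta(t_u):=[P(t)-P(t^{u-})]/(s_ma_m)$ has values in $[0,1]$, and
$D_u=\Delta(t_u)-\Delta(t_u+s_m)$. Therefore
$$
\int_0^1D_u\,dt_u=\int_0^{s_m}\Delta-\int_1^{1+s_m}\Delta\le s_m.
$$
Thus $\E\,D_m\le 2^{-m}$, and $D_m(t)\to 0$ almost surely. Fix such a $t$.

Suppose that $\nu\in\cM(\Om)$ and $\int(f+g_t)\,d\nu\le P(t)+\e$. Then
$P(t^{u\pm})\le P(t)+\e\pm s_ma_m\,\nu[u]$. These two inequalities confine
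$\nu[u]$ to an interval of length $D_u+2\e/(s_ma_m)$ which does not depend on
$\nu$. So for every $\mu\in\cM_{\min}(f+g_t)$,
\begin{equation}\label{iso}
\sum_{u\in\cA^{Q_m}}\big|\mu[u]-\nu[u]\big|\le D_m(t)+2\e\,(4q^2)^{m^d}\,w_m.
\end{equation}
The left hand side is non-decreasing in $m$. Taking $\e=0$ and $m\to\infty$ we
see that $\mu$ is the only ground state.

Let $\eta>0$ and take $\nu_m$ and $\phi_m$ as in Step~2, now for the function
$f+g_t$. Apply~\eqref{iso} to $\nu=\nu_m$ with $\e=3\|f+g_t\|_w/w_{k_m}$. We
have $(4q^2)^{m^d}\le k_m^b$ for $b=\eta^{-1}\log(4q^2)$. By Lemma~\ref{Lw} the
right hand side of~\eqref{iso} tends to $0$ along a subsequence. Since
$0\le\phi_m\le\kappa$, inequalities~\eqref{hphi} and~\eqref{phinu} give
$h(\mu)\le d\,\eta$. This holds for all $\eta>0$, so $h(\mu)=0$.
\qed

\section{Balanced tilings.}\label{sbal}

In this section $d=2$ and the sites are unit squares, which we call {\it cells}.
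Each side of a cell carries a bit, shared with the adjacent cell. The
{\it content} of a cell is the vector $c=(c_W,c_E,c_S,c_N)\in\{0,1\}^4$ of the
bits on its west, east, south and north sides. A {\it gate} is a subset
$R\subset\{0,1\}^4$, and we code it by $16$ bits. A {\it layout} on a set of
cells assigns a gate to each cell. A {\it filling} of the layout is a choice of
bits for which the content of each cell belongs to its gate.

A {\it layout of period $N$} is a map $\La$ from $(\Z/N\Z)^2$ to the set of
gates. Periods will always be powers of $2$, at least $2$. The {\it tiles} of
$\La$ are the pairs $(\pi,c)$ with $\pi\in(\Z/N\Z)^2$ and $c\in\La(\pi)$. We
call $\pi$ the {\it address} of the tile. A tile $(\pi',c')$ {\it matches}
$(\pi,c)$ on the east if $\pi'=\pi+(1,0)$ and $c'_W=c_E$, and on the north if
$\pi'=\pi+(0,1)$ and $c'_S=c_N$. An array of tiles is {\it legal} if adjacent
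tiles match. A filling of $\La$ on $Q_N$ is the same as a legal $N\times N$
array whose lower left address is $0$.

\begin{Definition}\label{Dsim}
A layout $\La'$ of period $N$ {\it simulates} a periodic layout $\La$ if there
is a bijection $\theta$, from the tiles of $\La$ to the fillings of $\La'$ on
$Q_N$, with the following properties.
\begin{enumerate}[(S1)]
\item Two fillings $\theta(b)$, $\theta(b')$ placed side by side agree on their
common boundary if and only if $b$ and $b'$ match. In particular $\theta$ sends
legal arrays to legal arrays.
\item Let $y$ range over the legal $2\times2$ arrays of $\La$, and let $(\pi,c)$
be its lower left tile. For each $p\in Q_N$ the array $\theta(y)|_{p+Q_2}$ is a
function of $(\La(\pi),c)$, or else a function of $(\pi,c_s)$ for one side $s$.
\item Each single bit of $\theta(\pi,c)$ is a function of $\pi$, or else a
function of $(\La(\pi),c)$.
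\item For each gate $R'$ and each $c'\in R'$, the number of cells of
$\theta(\pi,c)$ with gate $R'$ and content $c'$ depends only on $\pi$.
\end{enumerate}
\end{Definition}

Condition (S1) is the notion of simulation in~\cite{DRS}. The other three are
used as follows. For a function $g$ on the legal $2\times 2$ arrays of $\La'$,
define a function on the legal $2\times2$ arrays of $\La$ by
$$
\cL g(y):=\sum_{p\in Q_N}g\big(\theta(y)|_{p+Q_2}\big).
$$
A {\it tower} is a sequence of periodic layouts $\La_0,\La_1,\ldots$ in which
$\La_i$ simulates $\La_{i+1}$. We write $\cL$ for the operator at each level.

\begin{Lemma}\label{Lnil}
If $\La_0,\ldots,\La_4$ is a tower, then $\cL^4g$ is constant for every
function $g$ on the legal $2\times 2$ arrays of $\La_0$.
\end{Lemma}

\begin{proof}
At each level consider three spaces of functions of the lower left tile
$(\pi,c)$. Let $\cP$ be the functions of $\pi$, let $\cC$ be the functions of
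$(\La_i(\pi),c)$, and let $\cS$ be the sums over the four sides $s$ of functions
of $(\pi,c_s)$. By (S2), $\cL g\in\cS+\cC$. By (S3), $\cL\cS\subset\cP+\cC$. By
(S4), $\cL\cC\subset\cP$. Every address occurs exactly once in a filling of
$Q_N$, so $\cL\cP$ consists of constants. Thus $\cL^2g\in\cP+\cC$,
$\cL^3g\in\cP$ and $\cL^4g$ is constant.
\end{proof}

We now use the circuits, crossbars, wires and caps of Appendix~\ref{AC}. A
{\it circuit for} a layout $\La$ of period $2^n$ has as inputs the $2n$ bits of
$\pi$, and has $8n+16$ distinct output variables, whose values are the bits of
\begin{equation}\label{outs}
\pi,\qquad\pi+(1,0),\qquad\pi,\qquad\pi+(0,1),\qquad\La(\pi).
\end{equation}
Every periodic layout has a circuit.

\begin{Proposition}\label{Psim}
There is $C_0>0$ with the following property. If $\La$ has a circuit of size $S$
and $N\ge C_0S$ is a power of $2$, then some layout $\La'$ of period $N$
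simulates $\La$. The gate of $\La'$ at a given cell can be computed in time
polynomial in $\log N$ from $N$, $S$, the indices of the outputs, and the
definition of at most one variable of the circuit.
\end{Proposition}

\begin{proof}
A {\it double port} for a bit $b$ is a pair of consecutive boundary sides of a
block which carry $b$ and $1-b$. A {\it double wire} is a pair of adjacent
straight wires of the same length which leave a double port.

\medskip
{\it Step 1.} {\sl The module.}

By Corollary~\ref{Cports} there is a layout $M$ on a square whose fillings
correspond bijectively to the pairs $(R,z)$, with $R$ any gate and $z$ any
element of $\{0,1\}^4$, and whose boundary shows the following bits.
\begin{itemize}
\item A {\it bus}, at the same heights on the west and east sides. It consists
of the $16$ bits of $R$ and of a double port for each of the four bits of $z$.
\item On each side $s$, one more double port, for the bit $z_s$. We call these
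the {\it outer ports}. Opposite outer ports are aligned.
\item On the north side, a {\it test bit}, which is $1$ if and only if $z\in R$.
\end{itemize}
All the other boundary bits are $0$.

\medskip
{\it Step 2.} {\sl The content block.}

Place $16$ copies $M_a$, $a\in(\Z/2\Z)^4$, of the module in a row, two columns
apart. Put $M_0$ at the west end and a copy with $a_E=0$ at the east end. Join
the buses of consecutive copies $M_a$, $M_{a'}$ by straight wires. Whenever
$a_s\ne a'_s$, insert an inverter in both wires of the bit $z_s$, in the same
column. Then if $M_0$ is filled with $(R,c)$, each $M_a$ is filled with
$(R,c+a)$.

Above the test bit of $M_0$ put a cell with gate $\{(0,0,1,0)\}$, which forces
$c\in R$. Leave open the west, south and north outer ports of $M_0$, the east
outer port of the last module, and the bits of $R$ on the west side of $M_0$.
Put caps on all the other unused ports and on the other $15$ test bits. The
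result, completed to a rectangle with blank cells and with wires for the open
ports, is the {\it content block}. It does not depend on $\La$. Its fillings
correspond to the pairs $(R,c)$ with $c\in R$, and its side $s$ has a double
port for $c_s$.

\medskip
{\it Step 3.} {\sl The layout.}

Put the content block at the centre of $Q_N$, and run a double wire from each of
its four double ports straight to the border. Put the crossbar of the circuit in
the middle of one of the four quadrants. Cap its rows, except the east ends of
the output rows, which we continue as wires. Lead the five groups of wires
in~\eqref{outs} to the west, east, south and north borders of $Q_N$ and to the
content block, respectively. We route them so that:
\begin{itemize}
\item corresponding wires on opposite borders are aligned;
\item each border cell is blank or is a straight wire perpendicular to the
border, and the corner cells are blank;
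\item only the $16$ wires of $\La(\pi)$ come within distance $2$ of the content
block;
\item a wire meets a double wire only by crossing both of its strands at a right
angle.
\end{itemize}
Wires may cross and $S\ge 8n+16$. So for a suitable $C_0$ this can be done by a
fixed plan, in which each wire has a bounded number of straight segments. All
the remaining cells are blank. This defines $\La'$. Outside the crossbar and its
caps, $\La'$ consists of one fixed block and $O(n)$ segments with explicit
coordinates. Together with Lemma~\ref{Lcross} this gives the statement about
computing time.

\medskip
{\it Step 4.} {\sl Verification.}

A filling of $\La'$ on $Q_N$ is determined by the input $\pi$ of the crossbar
and by the vector $c$ in $M_0$. The only constraint on them is
$c\in R:=\La(\pi)$. This defines $\theta$. The west border shows $\pi$ and
$c_W$, and the east border shows $\pi+(1,0)$ and $c_E$ in the same places. The
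same holds vertically. This proves (S1).

The bits of the content block and of the four double wires are functions of
$(R,c)$. All the other bits are functions of $\pi$. This proves (S3).

If a $2\times 2$ square meets the content block, all its bits are functions of
$(R,c)$. Otherwise it meets at most one of the four double wires, and its bits
are functions of $\pi$ and of one $c_s$. This is also true when the square
sticks out of $Q_N$, because the contents of the border cells of the adjacent
blocks are determined by the bits on the common boundary. This proves (S2).

For (S4) we go through the cells whose content may depend on $c$.
\begin{itemize}
\item The $16$ modules have the same layout, and their fillings $(R,c+a)$ run
once through all the pairs $(R,z)$. Their total count depends only on $R$.
\item Since $c\in R$, exactly $\#R-1$ of the $15$ capped test bits are equal
to $1$.
\item The remaining cells are wire cells, inverters, caps and crossings attached
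to double ports. They come in pairs with the same gate, one receiving a bit $b$
and the other $1-b$. In a pair of crossings the transversal bit is the same in
both cells, and it is a function of $\pi$. So the unordered pair of contents
does not depend on $b$.\qedhere
\end{itemize}
\end{proof}

The next argument is the fixed point construction of~\cite{DRS}.

\begin{Proposition}\label{Pfix}
There is a periodic layout which has at least one tile and simulates itself.
\end{Proposition}

\begin{proof}
Given a Turing machine $\sM$ and $n\ge1$, let $N:=2^n$ and
$T:=2^{\lfloor n/4\rfloor}$. Run $\sM$ for $T$ steps on the $2n$ bits of
$\pi\in(\Z/N\Z)^2$. Let $\La_{\sM,n}(\pi)$ be the gate coded by the first $16$
symbols of the tape, reading every symbol other than $1$ as $0$.

Fix $\sM$. By (T1) in Appendix~\ref{AC}, with the obvious circuit for adding
$1$, the layout $\La_{\sM,n}$ has a circuit of size $O(T^2)=O(\sqrt N)$ in which
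the definition of each variable and the indices of the outputs can be computed
in time polynomial in $n$. For large $n$, Proposition~\ref{Psim} gives a layout
$\La'_{\sM,n}$, of the same period $N$, which simulates $\La_{\sM,n}$. For the
other $n$ let $\La'_{\sM,n}$ be blank.

A single algorithm computes $\La'_{\sM,n}(\pi)$ from $(\sM,\pi)$, reading $n$
from the length of $\pi$. For each fixed $\sM$ its running time is polynomial in
$n$. By (T2) there is a machine $\sM$ which on input $\pi$ writes
$\La'_{\sM,n}(\pi)$ in time polynomial in $n$. For large $n$ it stops in fewer
than $T$ steps, and then $\La_{\sM,n}=\La'_{\sM,n}$. This layout has a tile
because its corner cell is blank.
\end{proof}

\section{Stability of balanced ground states.}\label{sstab}

Let $d\ge2$ and let $\La_0,\La_1,\ldots$ be a finite or infinite tower, with
periods $N_0,N_1,\ldots$, such that $\La_0$ has a legal array on the whole
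plane. We first code these arrays with two symbols $0,1\in\cA$. Let $K$ be the
least multiple of $3$ with $(K/3)^2-1\ge\log_2(16N_0^2)$. Code each tile of
$\La_0$ by a $K\times K$ pattern. It has $1$'s on $\{0,1\}^2$, the bits of the
tile on the non-zero sites of $(3\Z)^2$, and $0$'s elsewhere. In a coded array
the only $2\times2$ squares of $1$'s are those at the corners of the blocks. We
call them {\it markers}.

Identify $\Z^2$ with $\Z^2\times\{0\}\subset\Z^d$. Let $X\subset\cA^{\Z^d}$ be
the set of configurations which do not depend on the last $d-2$ coordinates, and
whose restriction to $\Z^2$ is a translate of a coded legal array. Define
$$
f_0(x):=\begin{cases}
0&\text{if $x|_{Q_{3K}}=x'|_{Q_{3K}}$ for some $x'\in X$,}\\
1&\text{otherwise.}
\end{cases}
$$
Say that $x$ is {\it clean} on a set $B$ if $f_0(\si^px)=0$ for all $p\in B$.
Write
$$
L_0:=K,\qquad L_{i+1}:=N_i\,L_i.
$$
A {\it grid of level $i$} is a translate of the partition of $\Z^2$ into the
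squares $L_iz+\{0,\ldots,L_i-1\}^2$.

\begin{Lemma}\label{Lgrid}
Suppose that $x$ is clean on $B_\rho$ and $\rho\ge 2L_J$. Then $x|_{B_\rho}$
does not depend on the last $d-2$ coordinates, and there are nested grids of
levels $0,\ldots,J$ such that the squares of level $i$ inside $B_\rho$ code a
legal array of $\La_i$. The grids are determined by the restriction of $x$ to
any square of side $2L_J$ in $B_\rho\cap\Z^2$, in a way which commutes with
translations.
\end{Lemma}

\begin{proof}
Each window $p+Q_{3K}$, $p\in B_\rho$, shows a pattern of $X$. This gives the
first statement. Two adjacent windows share a marker, so all the markers lie on
one grid of level $0$. Two adjacent squares of this grid lie in one window, so
they code matching tiles.

Suppose that the squares of level $i$ code a legal array of $\La_i$. The address
of any one of them determines all the other addresses. We take the grid of level
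$i+1$ whose corners are at the address $0$. Each of its squares inside $B_\rho$
is a filling of $\La_i$, so it is the image under $\theta$ of a tile of
$\La_{i+1}$. Adjacent tiles match by (S1). Finally, a square of side $2L_J$
contains a complete square of each level, and this is all that was used to find
the grids.
\end{proof}

In particular $X$ is the set of configurations which are clean on $\Z^d$. So $X$
is a subshift of finite type, and an invariant probability $\nu$ is supported in
$X$ if and only if $\int f_0\,d\nu=0$.

The next estimate is a form of the strict boundary condition of~\cite{Mi2}. Its
point is that it is linear in the density of defects. We write
$\osc g:=\max g-\min g$.

\begin{Proposition}\label{Plin}
Suppose that the tower contains $\La_0,\ldots,\La_{j+4}$, and that
$g:\cA^{\Z^d}\to\re$ depends only on $x|_{Q_{L_j}}$. Then there is
$\bar g\in\re$ such that for all $\nu\in\cM(\cA^{\Z^d})$,
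$$
\Big|\int g\,d\nu-\bar g\,\Big|\le(7L_{j+4})^d\,\osc g\,\int f_0\,d\nu.
$$
\end{Proposition}

\begin{proof}
Let $L:=L_{j+4}$ and $D:=\{0,\ldots,L-1\}^2\subset\Z^2$. Put $\chi(x):=1$ if $x$
is clean on $B_{2L}$ and $D$ is a square of its grid of level $j+4$, and put
$\chi(x):=0$ otherwise.

Suppose that $\chi(x)=1$. The sum of $g(\si^px)$ over the sites $p$ of a square
of level $j$ in $D$ is a function $g_1$ of a legal $2\times2$ array of $\La_j$,
namely the one which has that square at its lower left. The sum over $p\in D$ is
then a value of $\cL^4g_1$. By Lemma~\ref{Lnil} this is a constant, which we
write as $L^2\,\bar g$. Thus $|g-\bar g|\le\osc g$ and
\begin{equation}\label{zero}
\forall x\in\cA^{\Z^d}\qquad\chi(x)\sum_{p\in D}\big[g(\si^px)-\bar g\big]=0.
\end{equation}

Let $\psi:=\sum_{p\in D}\chi\circ\si^{-p}$. If $p,p'\in D$, the cubes
$B_{2L}-p$ and $B_{2L}-p'$ share a square of side $2L$. If $x$ is clean on both
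cubes, they define the same grids by Lemma~\ref{Lgrid}. Hence at most one term
in $\psi(x)$ is non-zero. If $x$ is clean on $B_{3L}$, then the square of level
$j+4$ which contains the origin gives $\psi(x)=1$. Therefore
$$
0\le 1-\psi\le\sum_{p\in B_{3L}}f_0\circ\si^p.
$$
By~\eqref{zero} and the invariance of $\nu$ we have
$\int(g-\bar g)\,\psi\,d\nu=0$. Then
$$
\Big|\int(g-\bar g)\,d\nu\Big|=\Big|\int(g-\bar g)(1-\psi)\,d\nu\Big|
\le\osc g\cdot\#B_{3L}\cdot\int f_0\,d\nu.\qedhere
$$
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TC}:}

Take the infinite tower in which every $\La_i$ is the layout of
Proposition~\ref{Pfix}, of period $N$. The iterates under $\theta$ of a tile are
arbitrarily large legal arrays, so by compactness there is a legal array on the
plane. Let $X$ and $f_0$ be as above. Here $L_i=KN^i$.

If $x\in X$ and $\si^px=x$ with $p\in\Z^2$, then $p$ preserves the grids of $x$
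of all levels, and so $p=0$. Hence $X$ has no periodic configuration. By
Proposition~\ref{Plin}, all the invariant probabilities on $X$ give the same
integral to each function of finitely many coordinates. So there is only one,
$\mu_X$, and $\bar g=\int g\,d\mu_X$.

Let $\nu\in\cM(\cA^{\Z^d})$. If $g$ depends only on $x|_{B_n}$, $n\ge 1$, apply
Proposition~\ref{Plin} to a translate of $g$, with the least $j$ for which
$L_j\ge 2n+1$. We get
\begin{equation}\label{loc}
\Big|\int g\,d\nu-\int g\,d\mu_X\Big|\le C_1\,n^d\,\|g\|_\infty\int f_0\,d\nu,
\end{equation}
where $C_1$ depends only on $K$, $N$ and $d$.

For a general $g$ let $g_i(x)$ be the value of $g$ at the configuration which is
equal to $x$ on $B_{2^i}$ and to $0$ elsewhere. Then $g_i\to g$ uniformly,
$\|g_0\|_\infty\le\|g\|_\infty$ and $\|g_{i+1}-g_i\|_\infty\le\var_{2^i}g$.
Apply~\eqref{loc} to $g_0$ and to each $g_{i+1}-g_i$, and add. Since $\var_ng$
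is non-increasing, there is a constant $C_2$ such that
$$
\Big|\int g\,d\nu-\int g\,d\mu_X\Big|
\le C_2\Big(\|g\|_\infty+\sum_{n\ge1}n^{d-1}\var_ng\Big)\int f_0\,d\nu.
$$
Let $\e_0:=1/(2C_2)$. For $g$ as in the statement,
\begin{equation}\label{gap}
\int(f_0+g)\,d\nu\ge\int(f_0+g)\,d\mu_X+\tfrac 12\int f_0\,d\nu.
\end{equation}
The last term is positive unless $\nu=\mu_X$. So
$\cM_{\min}(f_0+g)=\{\mu_X\}$.

If $w$ is summable, the condition on $g$ holds in a ball of $C_w(\cA^{\Z^d})$.
By Lemma~\ref{Lgc}, a periodic ground configuration would give a periodic ground
state.
\qed

\medskip
\noindent{\bf Proof of Proposition~\ref{PD}:}

Let $\La_5$ be the layout of period $2$ in which every gate is $\{0,1\}^4$. Use
Proposition~\ref{Psim} to fix $\La_4,\ldots,\La_1$, each simulating the previous
one. For large $r$ use it once more to obtain $\La_0$, which simulates $\La_1$
and has period $r\le N_0<2r$. Then $K=O(\sqrt{\log r})$. So for large $r$ we
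have $3K\le r\le L_1$, and $f_0$ depends only on $x|_{Q_r}$.

Let $g$ depend only on $x|_{Q_r}$ and suppose that
$\osc g<\frac 12(7L_5)^{-2}$. Proposition~\ref{Plin} with $j=1$ shows that
$\int(f_0+g)\,d\nu\ge\bar g$ for every invariant $\nu$, with equality when $\nu$
is supported in $X$. So every invariant probability on $X$ is a ground state of
$f_0+g$. The bits in a legal array of $\La_5$ are arbitrary, and the coding is
injective. Hence $X$ has positive topological entropy, and it carries a measure
of positive entropy.
\qed

\appendix

\section{Entropy and coding.}\label{AE}

For a random variable $V$ with finitely many values and law $P$, let
$H(V):=-\sum_vP(v)\log P(v)$, and let $H(V|U):=H(U,V)-H(U)$. For every
probability vector $\rho$ we have Gibbs' inequality
\begin{equation}\label{gibbs}
H(V)\le-\E\log\rho(V).
\end{equation}
If the law of $V$ is the average of the laws of $V_1,\ldots,V_n$, then
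\begin{equation}\label{mix}
H(V)\le\log n+\frac 1n\sum_{i=1}^nH(V_i).
\end{equation}
The entropy per site of $\mu\in\cM(\Om)$ is
\begin{equation}\label{hinf}
h(\mu)=\lim_m\frac{H_\mu(Q_m)}{m^d}=\inf_m\frac{H_\mu(Q_m)}{m^d}.
\end{equation}
The variational principle says that the topological entropy of a compact
invariant set $Y\subset\cA^{\Z^d}$ is the supremum of $h(\mu)$ over the
invariant probabilities on $Y$. See Keller~\cite{Ke} for these facts.

The next lemma is a weak form of the strong functional representation lemma of
Li and El Gamal~\cite{LE}. The random map is theirs. We include a short proof of
the bound that we use.

\begin{Lemma}\label{Lcode}
There are constants $C_\de$, $\de>0$, with the following property. Let $(U,V)$
be a pair of random variables with finitely many values, where $V$ has at most
$\ell$ values. There is a random map $\Ga$ from the values of $U$ to the values
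of $V$, independent of $U$, such that $(U,\Ga(U))$ has the same law as $(U,V)$
and
$$
\forall\de>0\qquad H(\Ga(U)\,|\,\Ga)\le H(V)-H(V|U)+\de\log\ell+C_\de.
$$
\end{Lemma}

\begin{proof}
Discard the values of probability zero. Let $P(v)$ and $P(v|u)$ be the law and
the conditional law of $V$. Let $Z_v$ be independent exponential variables of
mean $1$, independent of $U$. Define $\Ga(u)$ as the value $v$ which minimizes
$Z_v/P(v|u)$, and let $M_u$ be the minimum. The quotients are independent
exponential variables with rates $P(v|u)$. Hence $\Ga(u)$ has law
$P(\,\cdot\,|u)$ and $M_u$ is exponential with mean $1$.

Let $\Sigma:=\sum_vP(v)/Z_v$ and $\rho(v):=P(v)/(Z_v\Sigma)$. Given $(Z_v)$, the
law of $V':=\Ga(U)$ depends only on $\Ga$. Apply~\eqref{gibbs} conditionally on
$(Z_v)$ and use that $Z_{V'}=M_U\,P(V'|U)$. We get
$$
H(V'\,|\,\Ga)\le-\E\log\rho(V')
=\E\log\frac{P(V'|U)}{P(V')}+\E\log M_U+\E\log\Sigma.
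$$
The first term is $H(V)-H(V|U)$. The second is at most $\log\E M_U=0$. For the
third let $s:=1/(1+\de)<1$ and $c_s:=\E\,Z_v^{-s}<\infty$. Then
$$
\E\log\Sigma\le\frac 1s\log\E\,\Sigma^s
\le\frac 1s\log\Big(c_s\sum_vP(v)^s\Big)
\le\frac 1s\log\big(c_s\,\ell^{1-s}\big)=\frac{\log c_s}{s}+\de\log\ell.\qedhere
$$
\end{proof}

\section{Circuits and machines.}\label{AC}

A {\it blank} cell has the gate $\{(0,0,0,0)\}$. A {\it wire} is a path of cells
whose gates force one common bit on the sides crossed by the path, and $0$ on
the other sides. Two wires may {\it cross} at a right angle, in a cell with the
gate $\{c_W=c_E,\;c_S=c_N\}$. An {\it inverter} has the gate
$\{c_E=1-c_W,\;c_S=c_N=0\}$. A {\it cap} allows any bit on one given side and
forces $0$ on the other three.

A {\it circuit} of size $S$ is a list of Boolean variables $v_1,\ldots,v_S$.
Each $v_i$ either is an input or is defined by $v_i=1-v_av_b$ for some
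$a\le b<i$. Any finite list of Boolean functions of the inputs, with repetitions
allowed, can be realized by distinct variables of a circuit.

\begin{Lemma}\label{Lcross}
For each circuit there is a layout on $\{1,\ldots,S\}^2$, called its
{\rm crossbar}, whose fillings correspond bijectively to the values of the
inputs. Both ends of row $j$ show $v_j$, and the top and bottom boundaries show
$0$. The gate at $(i,j)$ is determined by $i$, $j$ and the definition of $v_i$.
\end{Lemma}

\begin{proof}
Every gate requires $c_W=c_E$, so each row carries one bit. If $v_i$ is an
input, the gates in column $i$ also require $c_S=c_N=0$. If $v_i=1-v_av_b$, the
gate at $(i,j)$ also requires
$$
\begin{array}{ll}
c_S=c_N=0&\text{if $j<a$ or $j>i$,}\\
c_S=0,\quad c_N=c_W&\text{if $j=a<b$,}\\
c_N=1-c_Sc_W&\text{if $j=b>a$,}\\
c_S=0,\quad c_N=1-c_W\qquad&\text{if $j=a=b$,}\\
c_S=c_W,\quad c_N=0&\text{if $j=i$,}\\
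c_S=c_N&\text{for the other $j$.}
\end{array}
$$
Given the bits of the rows, column $i$ can be filled if and only if they satisfy
the definition of $v_i$, and then in exactly one way.
\end{proof}

\begin{Corollary}\label{Cports}
Given finitely many Boolean functions of some inputs, there is a layout on a
square whose fillings correspond bijectively to the values of the inputs, and
whose boundary shows the given functions and is $0$ elsewhere. The side on which
each function is shown, and its position relative to the middle of that side,
can be prescribed.
\end{Corollary}

\begin{proof}
Put a crossbar inside a large blank square, lead wires from the appropriate rows
to the boundary, and cap the other ends of the rows.
\end{proof}

We use two standard facts about one tape Turing machines. They are obtained in
the proofs of Theorems~9.30 and~6.3 in Sipser~\cite{Si}.

\begin{enumerate}[(T1)]
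\item For a machine $\sM$ and inputs of a given length smaller than $T$, the
tape after $T$ steps is computed by a circuit of size $O(T^2)$. This circuit is
a square array of copies of one circuit, which is obtained effectively from
$\sM$, and each copy reads its neighbours in the previous row. In particular,
for fixed $\sM$ the definition of its $i$-th variable can be computed in time
polynomial in $\log T$.

\item (Recursion theorem.) For every algorithm with two arguments there is a
machine $\sM$ which, on input $\pi$, first writes its own description and then
runs the algorithm on $(\sM,\pi)$. The first stage takes time polynomial in the
length of $\pi$.
\end{enumerate}

\end{document}
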